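\documentclass[12pt]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newtheorem*{thma}{Theorem A}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}

\title[Approximation by hyperbolic polynomials]{Approximation of
  convex bodies by hyperbolic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  We prove that hyperbolic polynomials approximate general convex
  bodies no better than polytopes do, up to a constant factor in the
  exponent. In every dimension $n\ge 2$ there is an explicit norm,
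  close to the Euclidean norm even in its second derivatives, whose
  unit ball can be approximated within a factor $1+\eps$ by a section
  of a hyperbolicity cone only in degree at least $(c/\eps)^{cn}$. A
  typical convex body behaves in a similar way. Semi-hyperbolic
  polynomials, in contrast, approximate every norm in degree linear in
  $n$. The proof combines the Helton-Vinnikov determinantal
  representation with an entropy estimate that adds up a loss from
  every coordinate and every scale.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\in\R[x_0,x_1,\dots,x_n]$ be a form of degree $d\ge 1$ and let
$e_0=(1,0,\dots,0)$. One says that $P$ is \emph{hyperbolic} with
respect to $e_0$ when $P(e_0)\ne 0$ and, for each $x\in\R^n$, the
polynomial $t\mapsto P(t,x)$ has real roots
\[
\lambda_1(x)\ge\dots\ge\lambda_d(x).
\]
G\r{a}rding \cite{Garding} proved that the set
\[
K_P=\{x\in\R^n:\lambda_1(x)\le 1\}
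\]
is then convex. It is the section $x_0=1$ of the closed hyperbolicity
cone of $P$, and such sets are called \emph{rigidly convex}. Any
interior direction of the cone can take the place of $e_0$, so we lose
nothing by fixing the direction, and we do so throughout. Rigidly
convex sets are the feasible sets of hyperbolic programming, where $d$
is the parameter of the barrier $-\log P$ (see \cite{Guler},
\cite{Renegar}). A polytope with $d$ facets comes from a product of
$d$ linear forms. A \emph{spectrahedron} $\{x:\sum x_jA_j\le I\}$,
with $d\times d$ self-adjoint matrices $A_j$, comes from a
determinant.

When $n=2$ there are no other examples. This is the theorem of Helton
and Vinnikov \cite{HV} which settled the conjecture of Lax (see
\cite{LPR}). We need only its Hermitian form, for which a proof can
also be found in \cite{Knese}.

\begin{thma}
  If $p\in\R[x_0,x_1,x_2]$ is hyperbolic of degree $d$ and $p(e_0)=1$,
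  then
\[
p(x_0,x_1,x_2)=\det(x_0I-x_1A-x_2B)
\]
for some self-adjoint $d\times d$ matrices $A,B$.
\end{thma}

In more variables, hyperbolic polynomials are now known to be more
expressive than matrices. Although strictly hyperbolic polynomials have
spectrahedral cones \cite{KN}, there are hyperbolicity cones that are
not spectrahedral \cite{OAI1}, and others that are not even
projections of spectrahedra \cite{OAI2}. Approximating a hyperbolicity
cone by spectrahedra to high accuracy can require matrices of
exponential size \cite{RRSW}; see also \cite{SS} on spectrahedral
approximations. These results limit what matrices can do. This paper
is about the limits of hyperbolic polynomials themselves: how
economically can they describe convex sets?

For a convex body $K\subset\R^n$ with $0$ in its interior, let
$d(K,\eps)$ be the least degree of a hyperbolic polynomial $P$ such
that
\[
K\subset K_P\subset(1+\eps)K.
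\]
Polytopes give $d(K,\eps)=O(\eps^{-(n-1)/2})$, by the theorem of
Dudley \cite{Dudley} and Bronshtein-Ivanov \cite{BI}. There are two
reasons to hope for a far better bound, with an exponent independent
of $n$. First, hyperbolic forms fill out a set with nonempty interior
\cite{Nuij}, so they have on the order of $d^n$ free coefficients,
while the $\eps$-entropy of convex bodies has order $\eps^{-(n-1)/2}$
\cite{Bronshtein}. Counting parameters therefore does not exclude
degree $\eps^{-1/2}$ in any dimension. Second, if we drop the single
requirement $P(e_0)\ne 0$, and so pass to the \emph{semi-hyperbolic}
polynomials of Knese \cite{Knese}, then degree
$O(n\eps^{-1}\log(2/\eps))$ does suffice for every symmetric body. The
same degree suffices for convex forms. Section \ref{sec:ex} has the
details.

The main theorem says that this hope is false, even for bodies that
are almost round. We write $|x|$ for the Euclidean norm.

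\begin{theorem}\label{mainthm}
  There is an absolute constant $c_0>0$ with the following property.
  Let $n\ge 2$, let $0<\delta<1$, and put $c=c_0\delta^4$. Then there
  is an explicit norm $h$ on $\R^n$ such that
\begin{itemize}
\item the functions $h(x)-(1-\delta)|x|$ and $(1+\delta)|x|-h(x)$ are
  convex, and
\item the unit ball $K$ of $h$ satisfies
\[
d(K,\eps)\ge (c/\eps)^{cn}\qquad\text{for every }\eps>0.
\]
\end{itemize}
\end{theorem}

The norm is constructed in Section \ref{sec:norm} and the lower bound
is proved in Section \ref{sec:main}. The first condition says that the
Hessian of $h$ lies between $1-\delta$ and $1+\delta$ times the
Hessian of the Euclidean norm, whose unit ball is described exactly in
degree two. The second is uniform in $n$ and $\eps$. For fixed $n$ it
gives a power of $1/\eps$ whose exponent grows linearly with the
dimension, and for a fixed $\eps<c$ it gives a degree exponential in
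$n$. We know of no earlier lower bound for $d(K,\eps)$ in which the
exponent of $1/\eps$ tends to infinity with $n$. The bound applies in
particular to the size of any spectrahedron approximating $K$.

Comparing with polytopes, we find the order of growth in the worst
case.

\begin{corollary}\label{cor}
  There are absolute constants $a,\eps_0>0$ such that for all $n\ge 2$
  and $0<\eps<\eps_0$,
\[
a\,n\log(1/\eps)\le \sup_K\,\log d(K,\eps)\le 2n\log(1/\eps),
\]
where $K$ runs over the convex bodies in $\R^n$ with $K=-K$.
\end{corollary}

The upper bound is attained by products of linear forms (Section
\ref{sec:ex}). Thus in the worst case the whole class of hyperbolic
polynomials improves on its most elementary members by at most a fixed
power.

Our proof is local, and this shows that difficult bodies are the rule.
Let $\mcK_n$ be the space of convex bodies in $\R^n$ with $0$ in the
interior. With the Hausdorff metric it is a Baire space.

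\begin{theorem}\label{typical}
  There is an absolute constant $a>0$ such that, for every $n\ge2$,
  the bodies $K\in\mcK_n$ with
\[
\limsup_{\eps\to0}\frac{\log d(K,\eps)}{\log(1/\eps)}\ge an
\]
contain a dense $G_\delta$ subset of $\mcK_n$.
\end{theorem}

This is proved in Section \ref{sec:typical}. Two limitations should be
stated at once. Our constants are very small, so we determine the
order of the exponent and not its value. Also, the theorems concern
sections of hyperbolicity cones and say nothing about their
projections.

The proofs study the function
\[
F(x)=\log\sum_{j=1}^d e^{\lambda_j(x)}.
\]
For large $\beta$, the function $F(\beta x)/\beta$ is a smoothing of
$\lambda_1$. Theorem A implies that along any line its derivative
cannot follow oscillations on scales much finer than $\beta^{-1/2}$.
The gradient of our norm does oscillate, at every scale and in each of
$n-1$ coordinates. Every such mismatch makes $F(\beta x)$ grow more
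slowly in $\beta$ than $\beta h(x)$. But $F(\beta x)$ starts with a
lead of only $\log d$, and it cannot fall far behind if $\lambda_1$ is
close to $h$.

Several ingredients are standard. The convexity of $F$ is a case of a
theorem of Bauschke, G\"uler, Lewis and Sendov \cite{BGLS}, and for
matrices $F$ is the smoothing used by Nesterov \cite{Nesterov}. The use
of Theorem A to transfer facts about two matrices to hyperbolic
polynomials goes back to \cite{LPR} and \cite{Gurvits}. Inequality
\eqref{ridge} below is a known trace inequality (see Chapter IX of
\cite{Bhatia}), and it is the ``ridge property'' familiar from the
theory of characteristic functions \cite{LO}. Integrating in $\beta$
is the usual way to compute an entropy in statistical mechanics. What
is new here is the construction of the norm and the summation over
coordinates and scales.

\section{Consequences of Theorem A}\label{sec:A}

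Fix a hyperbolic polynomial $P$ of degree $d$, normalized by
$P(e_0)=1$. By Newton's identities each power sum
$\sum_j\lambda_j(x)^k$ is a polynomial in $x$. The roots of $P(t,x)$
are $O(|x|)$ for complex $x$ as well, so $\sum_je^{\lambda_j(x)}$
extends to an entire function on $\C^n$. Hence $F$ is smooth on
$\R^n$. Clearly
\begin{equation}\label{sandwich}
\lambda_1\le F\le\lambda_1+\log d,\qquad F(0)=\log d.
\end{equation}

\begin{lemma}\label{lem:third}
  Let $x,v\in\R^n$ and $L(t)=F(x+tv)$. Then $L$ is convex. If $r>0$
  and $[t-r,t+r]\subset[t_-,t_+]$, then
\[
|L'''(t)|\le 6r^{-3}\exp\bigl(r\,(L'(t_+)-L'(t_-))\bigr).
\]
\end{lemma}

\begin{proof}
  Apply Theorem A to the ternary form
  $(y_0,y_1,y_2)\mapsto P(y_0,y_1x+y_2v)$. We get self-adjoint
  matrices $A,B$ such that the numbers $\lambda_j(x+tv)$ are the
  eigenvalues of $A+tB$. The entire function $Z(z)=\tr e^{A+zB}$
  therefore equals $e^{L}$ on the real line.

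  Let $X,Y$ be self-adjoint. H\"older's inequality for the Schatten
  norms and the unitary invariance of these norms give
\[
\bigl|\tr (e^{X/k}e^{iY/k})^k\bigr|
\le\|e^{X/k}e^{iY/k}\|_k^k=\|e^{X/k}\|_k^k=\tr e^X.
\]
By the Lie product formula, $|\tr e^{X+iY}|\le\tr e^X$. Thus
\begin{equation}\label{ridge}
|Z(t+is)|\le Z(t)\qquad(s,t\in\R).
\end{equation}
Since $\log|Z(t+is)|=L(t)-\tfrac12s^2L''(t)+O(s^4)$ as $s\to0$, we
get $L''\ge0$.

Now fix $t$ and put $W(z)=Z(t+z)e^{-L(t)-L'(t)z}$. Then $\log W$
vanishes to second order at $0$, so $W'''(0)=L'''(t)$. For $|z|\le r$,
inequality \eqref{ridge} and the monotonicity of $L'$ give
\[
|W(z)|\le W(\operatorname{Re}z)
\le\exp\bigl(r\,(L'(t_+)-L'(t_-))\bigr).
\]
Cauchy's estimate completes the proof.
\end{proof}

The degree does not appear in Lemma \ref{lem:third}. It enters only
through the next lemma.

\begin{lemma}\label{lem:entropy}
  For $x,y\in\R^n$ and $T>0$,
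\begin{gather}
\nabla F(x)\cdot y\le\lambda_1(y),\label{state}\\
\int_0^T\nabla F(\beta x)\cdot x\,d\beta\ge T\lambda_1(x)-\log d.
\label{entropy}
\end{gather}
\end{lemma}

\begin{proof}
  By Lemma \ref{lem:third}, $F$ is convex. So for $s>0$,
\[
F(x)+s\nabla F(x)\cdot y\le F(x+sy)\le s\lambda_1(y+x/s)+\log d.
\]
Divide by $s$ and let $s\to\infty$. Since $\lambda_1$ is continuous,
this gives \eqref{state}. The integral in \eqref{entropy} equals
$F(Tx)-F(0)$, so \eqref{entropy} follows from \eqref{sandwich}.
\end{proof}

\section{Construction of the norm}\label{sec:norm}

Let $\mcC\subset[0,1]$ be the Cantor set of numbers
\[
t=\sum_{j\ge1}a_j5^{-j},\qquad a_j\in\{0,2,4\}.
\]
The digits $a_j$ are determined by $t$. Define
\[
u(t)=\sum_{j:\,a_j=2}5^{-j}\qquad(t\in\mcC).
\]
If the digits of $t,t'\in\mcC$ first differ in position $j$, then
$|t-t'|\ge5^{-j}$ and $|u(t)-u(t')|\le\frac54\,5^{-j}$. Also
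$u(0)=u(1)=0$. Extend $u$ linearly across the gaps of $\mcC$ and by
zero outside $[0,1]$. The result has Lipschitz constant at most $5/4$
and takes values in $[0,1/4]$. So $\phi(t)=\int_0^tu$ also takes
values in $[0,1/4]$.

Put $m=n-1$ and write points of $\R^n$ as $x=(s,\xi)$ with $s\in\R$
and $\xi\in\R^m$. Fix, independently of $n$, a smooth function $\chi$
equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
f(\xi)=\chi(|\xi|^2)\cdot\frac1m\sum_{i=1}^m\phi(\sqrt m\,\xi_i),
\qquad g(s,\xi)=|s|\,f(\xi/s),
\]
with $g(0,\xi)=0$. Each of the two factors of $f$ is bounded and has a
bounded Lipschitz gradient, with Euclidean bounds independent of $m$.
For the second factor this holds because its gradient has entries
$m^{-1/2}u(\sqrt m\,\xi_i)$. Hence $\nabla f$ is Lipschitz with an
absolute constant $M\ge 1$.

The function $g$ is even, continuous and positively homogeneous of
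degree one. It vanishes where $|\xi|\ge\sqrt2\,|s|$, and its gradient
is locally Lipschitz away from $0$. At almost every $x$ with
$|\xi|<\sqrt2\,|s|$, its Hessian, as a quadratic form in
$w=(\sigma,\zeta)$, is
\[
D^2g(x)[w]=|s|^{-1}D^2f(\xi/s)[\zeta-\sigma\xi/s].
\]
This does not change if $w$ is replaced by its component $w^\perp$
orthogonal to $x$. Moreover $|\zeta-\sigma\xi/s|\le\sqrt3\,|w|$ and
$|x|\le\sqrt3\,|s|$. With the absolute constant $C_0=3\sqrt3\,M$ we
obtain, almost everywhere,
\[
|D^2g(x)[w]|\le C_0\,|w^\perp|^2/|x|.
\]
The form $|w^\perp|^2/|x|$ is the Hessian of the Euclidean norm. So
the functions $C_0|x|\pm g(x)$ are convex along every segment that
misses $0$, and by continuity they are convex on $\R^n$. They are even
and vanish at $0$, so they are also nonnegative.

Given $0<\delta<1$, set
\begin{equation}\label{defh}
\gamma=\delta/C_0,\qquad h(x)=|x|+\gamma g(x).
\end{equation}
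Then $h(x)-(1-\delta)|x|$ and $(1+\delta)|x|-h(x)$ are convex and
nonnegative. Thus $h$ is a norm, and it has the first property in
Theorem \ref{mainthm}.

We record one consequence. The function $2|x|-h(x)$ is convex, and
\[
|x+w|\le|x|+\frac{2x\cdot w+|w|^2}{2|x|}\qquad(x\ne0).
\]
It follows that
\begin{equation}\label{smooth}
h(x+w)\le h(x)+\nabla h(x)\cdot w+|w|^2
\qquad(|x|\ge1,\ w\in\R^n).
\end{equation}

\section{Proof of Theorem \ref{mainthm}}\label{sec:main}

We test $P$ at the points
\[
x(\mathbf t)=\bigl(1,\,t_1/\sqrt m,\dots,t_m/\sqrt m\bigr),
\qquad\mathbf t=(t_1,\dots,t_m)\in[0,1]^m.
\]
At these points $1\le|x|\le\sqrt2$, and the cutoff $\chi$ has value
$1$ and derivative $0$. Writing $\partial_i=\partial/\partial\xi_i$,
we have
\begin{equation}\label{gradh}
\sqrt m\,\partial_ih(x(\mathbf t))
=\frac{t_i}{|x(\mathbf t)|}+\gamma u(t_i).
\end{equation}

For an integer $J\ge0$, let $\mcC_J$ be the set of points of $\mcC$
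whose first $J$ digits are $0$. Let $\nu_J$ be the probability measure
on $\mcC_J$ under which the remaining digits are independent and
uniform on $\{0,2,4\}$. Theorem \ref{mainthm} uses only $J=0$; larger
$J$ will be needed for Theorem \ref{typical}. Set
\[
C_1=25000,\qquad\kappa=\frac{\gamma^2}{400\,C_1},\qquad
c_1=\frac{\kappa^2}{132}.
\]
Note that $c_1$ is an absolute multiple of $\delta^4$.

The next lemma gives the mismatch in one coordinate at one scale. It
holds for every hyperbolic $P$, whether or not $\lambda_1$ is close
to $h$.

\begin{lemma}\label{lem:mismatch}
  Let $b>25^J$ and $1\le i\le m$. Fix $t_l\in[0,1]$ for $l\ne i$, and
  regard $x=x(\mathbf t)$ as a function of $t=t_i$. Put
\[
E(t)=\sqrt m\,\bigl((\partial_iF)(mb\,x)-\partial_ih(x)\bigr).
\]
Then the set $S=\{t\in\mcC_J:|E(t)|\ge\kappa/\sqrt b\}$ satisfies
$\nu_J(S)\ge1/33$.
\end{lemma}

\begin{proof}
  Let $L(t)=F(mb\,x)$. This is the restriction of $F$ to a line, so
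  Lemma \ref{lem:third} applies to it. By \eqref{gradh},
\begin{equation}\label{E}
E=L'/b-q-\gamma u,\qquad q(t)=\frac{t}{\sqrt{\alpha+t^2/m}},
\end{equation}
where $\alpha=1+\frac1m\sum_{l\ne i}t_l^2\ge1$. On $[0,1]$ we have
$0\le q'\le1$ and $|q''|\le3$.

Let $j$ be the least integer with $5^{-j}\le b^{-1/2}$, and put
$r=5^{-j}$. Then $j>J$ and
\[
1/25<br^2\le1.
\]
Let $k$ be the least integer with $2\cdot5^{-k}\le\gamma/(2C_1)$, and
put $\theta=2\cdot5^{-k}$. Then $k\ge1$ and
\[
\frac{\gamma}{10\,C_1}<\theta\le\frac{\gamma}{2C_1}.
\]

From a point $t\in\mcC_J$ we make five points of $\mcC_J$ by
overwriting digits. The points $\tau_-$ and $\tau_+$ are obtained by
setting digit $j$ equal to $0$ and to $4$, respectively. For
$l=0,2,4$, the point $\tau_l$ is obtained by setting digit $j$ equal
to $2$ and digit $j+k$ equal to $l$. Then
\[
\tau_+-\tau_-=4r,\qquad \tau_2-\tau_0=\tau_4-\tau_2=\theta r,\qquad
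[\tau_0-r,\tau_4+r]\subset[\tau_-,\tau_+].
\]
The inclusion holds because the digits after position $j$ contribute a
number between $0$ and $r$. From the definition of $u$,
\begin{equation}\label{udiff}
u(\tau_+)=u(\tau_-),\qquad
u(\tau_0)-2u(\tau_2)+u(\tau_4)=-\theta r.
\end{equation}

We claim that at least one of the five points lies in $S$. Suppose
not. Then $|E|<\kappa/\sqrt b<5\kappa r$ at all five. By \eqref{E} and
\eqref{udiff},
\[
r\,(L'(\tau_+)-L'(\tau_-))\le br(4r+10\kappa r)\le5.
\]
Lemma \ref{lem:third} now gives $|L'''|\le6e^5r^{-3}$ on
$[\tau_0,\tau_4]$. So on that interval
\[
|(L'/b-q)''|\le\frac{6e^5}{br^3}+3\le\frac{150e^5+3}{r}
\le\frac{C_1}{r}.
\]
The second difference of $L'/b-q$ at the equally spaced points
$\tau_0,\tau_2,\tau_4$ therefore has absolute value at most
$C_1\theta^2r\le\gamma\theta r/2$. Using \eqref{E} and \eqref{udiff}
once more,
\[
E(\tau_0)-2E(\tau_2)+E(\tau_4)\ge\frac{\gamma\theta r}{2}
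>\frac{\gamma^2r}{20\,C_1}=20\kappa r.
\]
But the left side is less than $4\cdot5\kappa r$. This contradiction
proves the claim.

Finally, let $t$ have distribution $\nu_J$. The distribution of each
of $\tau_\pm$ is $\nu_J$ conditioned on one digit, so it is at most
$3\nu_J$. The distribution of each of $\tau_0,\tau_2,\tau_4$ is
$\nu_J$ conditioned on two digits, so it is at most $9\nu_J$. The
claim gives $1\le(2\cdot3+3\cdot9)\,\nu_J(S)$.
\end{proof}

We now sum over coordinates and integrate over scales. Let
$X_J=\{x(\mathbf t):\mathbf t\in\mcC_J^m\}$, and let $U_J$ be the set
of points of $\R^n$ at distance at most $5^{-J}$ from $X_J$.

\begin{proposition}\label{prop:local}
  Let $P$ be hyperbolic of degree $d$ and let $\eta>0$. If
  $h-\eta\le\lambda_1\le h$ on $U_J$, then
\[
\log d\ge c_1m\log\frac{c_1}{e\,25^J\eta}.
\]
\end{proposition}

\begin{proof}
  Put $b_1=c_1/\eta$. We may assume $b_1>25^J$, since otherwise the
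  asserted bound is negative. For $x\in X_J$ and $b>0$ write
\[
\rho=\nabla F(mb\,x),\qquad G(x,b)=h(x)-\rho\cdot x.
\]
By \eqref{entropy} with $T=mb_1$ and the substitution $\beta=mb$,
\begin{equation}\label{upper}
m\int_0^{b_1}G(x,b)\,db\le\log d+mb_1\,(h(x)-\lambda_1(x))
\le\log d+c_1m.
\end{equation}

To bound $G$ from below, let $|w|\le5^{-J}$. Then $x+w\in U_J$, so by
\eqref{state} and \eqref{smooth},
\[
\rho\cdot(x+w)\le\lambda_1(x+w)\le h(x+w)
\le h(x)+\nabla h(x)\cdot w+|w|^2.
\]
That is,
\begin{equation}\label{gap}
G(x,b)\ge(\rho-\nabla h(x))\cdot w-|w|^2.
\end{equation}
Taking $w=0$ shows that $G\ge0$ for all $b>0$.

Now let $b>25^J$. Call an index $i\in\{1,\dots,m\}$ \emph{bad} if
\[
|(\partial_iF)(mb\,x)-\partial_ih(x)|\ge\kappa/\sqrt{mb},
\]
and let $N(x,b)$ be the number of bad indices. Define $w$ as follows.
For a bad index $i$, its $\xi_i$ coordinate has absolute value
$\kappa/(2\sqrt{mb})$ and the sign of
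$(\partial_iF)(mb\,x)-\partial_ih(x)$. All its other coordinates are
zero. Then $|w|\le\kappa/(2\sqrt b)\le5^{-J}$, and \eqref{gap} gives
\[
G(x,b)\ge\frac{\kappa^2}{4mb}\,N(x,b).
\]
Let $x=x(\mathbf t)$, where $t_1,\dots,t_m$ are independent with
distribution $\nu_J$. By Lemma \ref{lem:mismatch} and Fubini's
theorem, each index is bad with probability at least $1/33$. So the
mean of $N(x,b)$ is at least $m/33$, and the mean of $G(x,b)$ is at
least $c_1/b$. Taking means in \eqref{upper}, we conclude that
\[
c_1m\log\frac{b_1}{25^J}\le\log d+c_1m,
\]
which is the assertion.
\end{proof}

To finish, let $K$ be the unit ball of $h$ and suppose
$K\subset K_P\subset(1+\eps)K$. Since $\lambda_1$ is positively
homogeneous, these inclusions say that
\begin{equation}\label{gauge}
\frac{h}{1+\eps}\le\lambda_1\le h\quad\text{on }\R^n.
\end{equation}
On $U_0$ we have $h\le2(\sqrt2+1)<5$. So Proposition \ref{prop:local}
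applies with $J=0$ and $\eta=5\eps$. Put $c=c_1/14$, which is an
absolute multiple of $\delta^4$. Since $5e<14$ and $c_1m\ge cn$, we
get for $\eps\le c$
\[
\log d\ge c_1m\log(c/\eps)\ge cn\log(c/\eps).
\]
For $\eps>c$ the asserted bound is less than $1$. Theorem
\ref{mainthm} is proved.

\section{Examples and proof of Corollary \ref{cor}}\label{sec:ex}

In this section $h$ is an arbitrary norm on $\R^n$, $K$ is its unit
ball, and $0<\eps\le1$. The constructions are standard; compare
\cite{Barvinok} and the survey \cite{BV}.

Let $\ell_1,\dots,\ell_N$ be a maximal $\frac{\eps}{1+\eps}$-separated
subset of the dual unit ball, with distances measured in the dual
norm. Comparing volumes gives $N\le(3+2/\eps)^n$, and maximality gives
\[
\frac{h}{1+\eps}\le\max_i\ell_i\le\max_i|\ell_i|\le h.
\]
The polynomial $\prod_i(x_0-\ell_i(x))$ is hyperbolic with
$\lambda_1=\max_i\ell_i$. Hence
\[
d(K,\eps)\le(3+2/\eps)^n,
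\]
which is at most $\eps^{-2n}$ when $\eps\le1/3$. On the other hand,
take $\delta=1/2$ in Theorem \ref{mainthm}. For $\eps\le c^2$ the
lower bound there is at least $\eps^{-cn/2}$. This proves Corollary
\ref{cor}.

Next we show that the condition $P(e_0)\ne0$ is responsible for the
lower bound. Following \cite{Knese}, a form $Q$ is semi-hyperbolic
with respect to $e_0$ if each of the polynomials $t\mapsto Q(t,x)$,
$x\in\R^n$, is real-rooted or is the zero polynomial. Let
$S_k=\sum_i\ell_i^{2k}$ for $k\ge1$, and put
\[
Q(x_0,x)=S_k(x)\,x_0^2-S_{k+1}(x).
\]
This is a semi-hyperbolic form of degree $2k+2$. Indeed
$Q(t,0)\equiv0$, while for $x\ne0$ the roots are $\pm\mu(x)$, where
$\mu=(S_{k+1}/S_k)^{1/2}$. Clearly $\mu\le\max_i|\ell_i|$. H\"older's
inequality $S_k\le N^{1/(k+1)}S_{k+1}^{k/(k+1)}$ gives
\[
\mu\ge(S_{k+1}/N)^{1/(2k+2)}\ge N^{-1/(2k+2)}\max_i|\ell_i|.
\]
As soon as $2k+2\ge\log N/\log(1+\eps)$, we therefore have
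\[
\frac{h}{(1+\eps)^2}\le(S_{k+1}/N)^{1/(2k+2)}\le\mu\le h.
\]
After replacing $\eps$ by $\eps/3$, we see that the largest root of a
semi-hyperbolic form of degree $O(n\eps^{-1}\log(2/\eps))$ can satisfy
\eqref{gauge}. The same inequalities show that the set
$\{S_{k+1}\le N\}$, which is cut out by one convex form of this
degree, lies between $K$ and $(1+\eps)K$. For the norms of Theorem
\ref{mainthm} and a fixed small $\eps$, convexity and
semi-hyperbolicity thus cost a degree linear in $n$, whereas
hyperbolicity costs a degree exponential in $n$.

\section{Proof of Theorem \ref{typical}}\label{sec:typical}

Let $h$ be the norm \eqref{defh} with $\delta=1/2$, so that $c_1$ is
an absolute constant. Call $K'\in\mcK_n$ \emph{difficult} if there is
a constant $C$, depending on $K'$, such that
\[
d(K',\eps)\ge C^{-1}\eps^{-c_1m}\quad\text{for all }\eps>0.
\]

We first show that difficult bodies are dense. Let $K\in\mcK_n$ have
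gauge (Minkowski functional) $h_K$. Let $x_*=x(\mathbf 0)=(1,0)$, and
choose a linear functional $\ell\le h_K$ with $\ell(x_*)=h_K(x_*)$.
For $\omega>0$ the function
\[
h'=\max(h_K,\ \ell+\omega h)
\]
is the gauge of a body $K'\in\mcK_n$. Since
$h_K\le h'\le h_K+\omega h$, we have $K'\to K$ as $\omega\to0$. Fix
$\omega$. Near $x_*$ we have $h'=\ell+\omega h$. The set $U_J$ lies
within distance $2\cdot5^{-J}$ of $x_*$, so we can fix $J$ such that
this identity holds on $U_J$.

Suppose $K'\subset K_P\subset(1+\eps)K'$, so that
$(1-\eps)h'\le\lambda_1\le h'$. The form $P(\omega x_0+\ell(x),x)$ is
hyperbolic of the same degree as $P$, and its largest root is
$(\lambda_1-\ell)/\omega$. On $U_J$ this root lies between $h-\eta$
and $h$, where $\eta=\eps\,\omega^{-1}\max_{U_J}h'$. By Proposition
\ref{prop:local}, $K'$ is difficult.

Put $a=c_1/3$, so that $an<c_1m$. For $k\ge1$, let $O_k$ be the
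interior of the set of $K\in\mcK_n$ such that
$d(K,\eps)\ge\eps^{-an}$ for some $\eps<1/k$. We claim that $O_k$
contains every difficult body $K'$. Choose $\eps<1/k$ so small that
$d(K',7\eps)\ge\eps^{-an}$. All $K$ near $K'$ satisfy
$K'\subset(1+\eps)K$ and $K\subset(1+\eps)K'$. For such $K$, the
inclusions $K\subset K_P\subset(1+\eps)K$ imply
\[
K'\subset(1+\eps)K_P\subset(1+\eps)^3K'\subset(1+7\eps)K'.
\]
A dilate of $K_P$ is rigidly convex of the same degree. Hence
$d(K,\eps)\ge d(K',7\eps)\ge\eps^{-an}$, which proves the claim.

Each $O_k$ is thus open and dense. Their intersection is a dense
$G_\delta$ set, and every body in it satisfies the inequality of
Theorem \ref{typical}.

\section{Concluding questions and remarks}

The proof uses little about $P$. Besides smoothness of $F$ and the
bounds \eqref{sandwich}, it needs only inequality \eqref{ridge} on
each line. The matrices behind that inequality change from line to
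line and need not fit together. This is why a determinantal
representation in three variables can restrict all hyperbolic
polynomials, including those whose cones are not spectrahedral.

Define
\[
\alpha_n=\sup_{K\in\mcK_n}\ \limsup_{\eps\to0}
\frac{\log d(K,\eps)}{\log(1/\eps)}.
\]
By Theorem \ref{mainthm} and approximation by polytopes,
$cn\le\alpha_n\le(n-1)/2$ for an absolute $c>0$. We have made no
effort to optimize $c$, and our lower bound is of no practical use in
small dimensions.

\begin{question}
  What is $\alpha_n$? In particular, is $\alpha_n<(n-1)/2$ for
  $n\ge3$, so that hyperbolic polynomials gain some power of $\eps$
  over polytopes?
\end{question}

Auxiliary variables are outside the reach of our argument. For a
projection of a rigidly convex set, the natural substitute for $F$ is
its infimum over the extra variables, and Lemma \ref{lem:third} does
not survive this operation. Our norm is built from a sum of functions
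of one variable, a structure that auxiliary variables are well suited
to exploit, so a different body may be needed as well.

\begin{question}
  Is there a convex body in $\R^n$ for which approximation within a
  factor $1+\eps$ by a projection of a rigidly convex set, of any
  dimension, still requires degree $\eps^{-cn}$?
\end{question}

\end{document}
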